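\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=3cm]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{question}[thm]{Question}
\newtheorem*{mainthm}{Theorem \ref{main}}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Ima}{\operatorname{Im}}
\newcommand{\step}[1]{\medskip\noindent\textbf{#1}}

\begin{document}

\title{The least entropy of pseudo-Anosov maps on punctured surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $l_{g,n}$ be the least entropy of a pseudo-Anosov map on a surface of genus $g$ with $n$ punctures. We compute $(2g-2+n)\,l_{g,n}$ up to a universal additive constant, for all $g\ge2$ and $n\ge0$. The answer depends on the common factors of $n$ and $g-1$. It follows that $l_{g,n}$ is uniformly comparable to $\log(2+n/g)/(g+n)$, and that $l_{g,n}\sim(\log n)/n$ in each fixed genus. This answers questions of Yazdi and of Kin and Takasawa.
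\end{abstract}

\maketitle

\section{Introduction}

Write $S_{g,n}$ for the orientable surface of genus $g$ with $n$ punctures, and $\mathrm{Mod}(S_{g,n})$ for its mapping class group, whose elements may permute the punctures. A mapping class that is neither periodic nor reducible contains a \emph{pseudo-Anosov} homeomorphism $f$ \cite{Th88,FLP}. Such a map expands one measured foliation by the \emph{stretch factor} $\lambda(f)>1$ and contracts a transverse one by the same factor. Its entropy is $\log\lambda(f)$. We study
\[ l_{g,n}=\min\{\log\lambda(f)\mid f\in\mathrm{Mod}(S_{g,n})\text{ is pseudo-Anosov}\}, \]
which is also the systole of moduli space in the Teichm\"uller metric.

Penner \cite{Pe} proved that $l_{g,0}$ is comparable to $1/g$, and that in general
\begin{equation}\label{penner}
l_{g,n}\ge\frac{\log2}{12g-12+4n}.
\end{equation}
This bound has the right order in genus zero and one \cite{HK,Ts}, and along each ray of rational slope $g/n>0$ \cite{Va}. On the other hand, Tsai \cite{Ts} found that for fixed $g\ge2$ the order is $(\log n)/n$, with constants depending on $g$. Yazdi \cite{Y1} improved her lower bound to $c_\alpha g^{-2-\alpha}\log|\chi|/|\chi|$ for any $\alpha>0$, where $\chi=2-2g-n$. Kin and Takasawa \cite{KT} showed that $\limsup_n n\,l_{g,n}/\log n\le2$ for infinitely many $g$, and asked whether the limit exists and what it is.

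The closest earlier result in two variables is Yazdi's theorem \cite{Y2} that $l_{g,n}$ is uniformly comparable to $1/g$ in the region $g\ge Cn\log^2n$. He asked for the behaviour on the rest of the $(g,n)$ plane, and in particular on cones $r_1n<g<r_2n$.

We treat the whole range $g\ge2$, with an additive rather than a multiplicative error. Let $W\colon[0,\infty)\to[0,\infty)$ be the Lambert function, defined by $W(x)e^{W(x)}=x$. Let $m(g,n)$ be the largest divisor of $g-1$ that is coprime to $n$.

\begin{thm}\label{main}
There is a universal constant $A$ such that for all $g\ge2$ and $n\ge0$,
\[ \left|\,(2g-2+n)\,l_{g,n}-\min\left\{W\Big(\frac{n}{m(g,n)}\Big),\ 2\,W\Big(\frac ng\Big)\right\}\right|\le A. \]
\end{thm}

\begin{cor}\label{order}
There are universal constants $B_1,B_2>0$ such that for all $g\ge2$ and $n\ge0$,
\[ B_1\,\frac{\log(2+n/g)}{g+n}\le l_{g,n}\le B_2\,\frac{\log(2+n/g)}{g+n}. \]
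\end{cor}

In particular $l_{g,n}$ is comparable to $1/g$ exactly when $n/g$ stays bounded. The lower bound is also stronger than the bound $c\,g^{-1}\log|\chi|/|\chi|$ conjectured in \cite{Y1}.

\begin{cor}\label{limit}
For fixed $g\ge2$ we have $n\,l_{g,n}=\log n-\log\log n+O_g(1)$ as $n\to\infty$. Hence
\[ \lim_{n\to\infty}\frac{n\,l_{g,n}}{\log n}=1. \]
\end{cor}

The arithmetic term in Theorem \ref{main} cannot be removed. For $n=(g-1)^2$ we have $m(g,n)=1$ and $m(g,n+1)=g-1$, so $l_{g,n}/l_{g,n+1}\to2$ as $g\to\infty$. Thus one extra puncture can asymptotically halve the least entropy.

The upper bounds come from many fibrations of a few $3$-manifolds, a method due to McMullen \cite{Mc} and used in \cite{KT,Y2}. For the lower bounds we start from a periodic point of negative index, as in \cite{Ts,Y1}. Those papers then estimate the entropy of a power of the map. We instead count the punctures along the leaves issuing from the periodic point, and analyse the maps for which this count is nearly sharp.

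\section{Background}

The letters $C$ and $c$ denote positive universal constants, which may change from line to line. We use that $W(x)=\log(x/W(x))\le x$ for $x>0$, that $W(ax)\le W(x)+\log a$ for $a\ge1$, and that $W(x)=\log x-\log\log x+o(1)$ as $x\to\infty$.

\subsection{Flat structures and rays}\label{flat}
We regard a pseudo-Anosov map of $S_{g,n}$ as a homeomorphism $f$ of a closed surface $S$ with $n$ marked points. The foliations define a flat metric whose cone angles are multiples of $\pi$, and the angle $\pi$ occurs only at marked points. The map multiplies horizontal lengths by $\lambda=e^h$ and vertical lengths by $\lambda^{-1}$. Thus $f^j$ is $e^{2|j|h}$-quasiconformal.

A \emph{ray} is a horizontal half-leaf issuing from a periodic point, its \emph{root}. Its \emph{period} is the number of rays in its orbit. A power of $f$ expands the ray, so the root is its only periodic point. In particular it meets no other singular or marked point, and distinct rays are disjoint away from their roots. The index of a fixed point $x$ of $f^j$ is
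\begin{equation}\label{index}
1-\#\{\text{rays at $x$ that are invariant under }f^j\}.
\end{equation}

\subsection{Fibered 3-manifolds}
A monodromy is pseudo-Anosov if and only if its mapping torus is hyperbolic \cite{Th98}, so this property passes from one fibration of a manifold to all others. We also need the following; see \cite{Th86,Fr,Mc}.

\begin{thm}[Thurston, Fried]\label{cone}
Let $M$ be the mapping torus of a pseudo-Anosov map of a compact surface, with fiber class $\theta\in H^1(M;\Z)$. There are an open cone $\mathcal C\ni\theta$ in $H^1(M;\R)$, a linear functional $x$, a continuous function $h\colon\mathcal C\to\R$ homogeneous of degree $-1$, and a class $d_T\in H_1(T)$ for each boundary torus $T$, with the following properties for every primitive integral $a\in\mathcal C$.
\begin{enumerate}
\item The class $a$ is a fibration with connected fiber of Euler characteristic $-x(a)$. Its monodromy is pseudo-Anosov of entropy $h(a)$.
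\item The fiber has $[\Z:a(H_1(T))]$ boundary circles on $T$. They are permuted transitively, and carry $a(d_T)$ prongs in total.
\end{enumerate}
\end{thm}

Capping off an orbit of boundary circles with at least two prongs each leaves the map pseudo-Anosov, with the same stretch factor.

Suppose that a closed orientable manifold $G$ is glued from Seifert manifolds with hyperbolic base orbifolds, along at least one torus, and that the fibers do not match on any gluing torus. Then this is its JSJ decomposition \cite{JS,Jo}. So $G$ is aspherical and not Seifert fibered, every $\pi_1$-injective map of a torus is homotopic into a piece, and every incompressible embedded torus is isotopic to a union of fibers in a piece.

\subsection{Entropy of return maps}
Let $V$ be a smooth vector field on a closed oriented $3$-manifold $G$. Let $\omega$ be a closed $1$-form with $\omega(V)>0$ whose group of periods is $\Z$. Then $\omega$ defines a fibration with connected fiber $S$, and $V$ defines a return map $f\colon S\to S$. A closed orbit $K$ meets $S$ in $\int_K\omega$ points.

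\begin{lem}\label{entropy}
Suppose that $f$ represents a pseudo-Anosov class of $S\setminus K$ with stretch factor $\lambda$. Let $h>0$. Suppose that each recurrent point $p$ is the start of arbitrarily long orbit segments $\gamma$ along which the linearized flow on $TG/V$ has norm at most $b(p)\exp(h\int_\gamma\omega)$, for some $b(p)<\infty$. Then $\log\lambda\le h$.
\end{lem}

\begin{proof}
The segment $\gamma$ crosses $S$ a number of times within $1$ of $\int_\gamma\omega$. So every ergodic measure of $f$ has both Lyapunov exponents at most $h$. By Ruelle's inequality \cite{Ru}, its entropy is at most $h$ if at most one exponent is positive, and is zero (use $f^{-1}$) if both are. Hence the topological entropy of $f$ is at most $h$. It is at least $\log\lambda$ by \cite{Bo} and \cite[Expos\'e 10]{FLP}.
\end{proof}

\subsection{Quasiconformal maps of strips}

\begin{lem}\label{qc}
Let $\eta$ be a $D$-quasiconformal map from $\{0<\Ima z<H\}$ onto $\{0<\Ima z<H'\}$, where $H\ge10$. Suppose that $\eta$ commutes with $z\mapsto z+1$ and preserves the lower boundary line.
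\begin{enumerate}
\item If $D\le2$, there is $v\in\R$ such that $|\eta(z)-z-v|\le C\log D$ for $0\le\Ima z\le1$. The translation number of $\eta|_\R$ is within $C\log D$ of $v$.
\item $\Ima\eta(z)\ge\Ima(z)/D-1$ for all $z$.
\end{enumerate}
\end{lem}

\begin{proof}
Extend $\eta$ to $\mathbb C$ by repeated reflection, and put $v=\eta(0)$. Then $\eta-v$ fixes $0$ and $1$. By a theorem of Teichm\"uller it moves each point a distance at most $\log D$ in the hyperbolic metric of $\mathbb C\setminus\{0,1\}$ \cite[Chapter III]{Ah}. This gives (1) on the unit square, and periodicity does the rest.

For (2), divide by $\Z$. The annulus below $z$ has modulus $\Ima z$, and its image separates $\eta(z)$ from the lower boundary. By Gr\"otzsch's theorem \cite[Chapter III]{Ah}, the image has modulus at most $\Ima\eta(z)+(\log4)/2\pi$.
\end{proof}

The same statements hold at the upper boundary.

\section{Construction of the maps}

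\begin{thm}\label{upper}
Let $g\ge2$ and $n\ge1$.
\begin{enumerate}
\item If $m$ divides $g-1$ and is coprime to $n$, then $n\,l_{g,n}\le W(n/m)+C$.
\item In all cases, $n\,l_{g,n}\le2W(n/g)+C$.
\end{enumerate}
\end{thm}

\begin{proof}\ \\
\textbf{Outline:} We glue $q=1$ or $q=2$ Seifert blocks in a cycle, and take a knot $K$ that passes once through each. The fibrations of the resulting manifold give the required pairs $(g,n)$. We bound the entropy using a flow that runs around the cycle and slows down near the singular fibers.

\step{Step 1: The block.} Let $r\ge3$ be odd. Take the cylinders $[0,\frac12]\times\R/r\Z$ and $[\frac12,1]\times\R/r\Z$, with coordinates $(s,y)$. For $i\in\Z$ and $0\le v\le1$, glue $(\frac12,i+v)$ in the first to $(\frac12,-i+v)$ in the second. Since $r$ is odd, the points $(\frac12,i)$ all become one point. The resulting surface $P$ is an $r$-fold cyclic cover of the annulus $[0,1]\times\R/\Z$, branched only over $(\frac12,0)$. We give $P$ the smooth structure of a branched cover of Riemann surfaces. A generator $\rho$ of the deck group adds $1$ to $y$ on the first cylinder and subtracts $1$ on the second. Put
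\[ Z=(P\times\R)\big/\big((p,t)\sim(\rho(p),t+1)\big). \]
The $t$-lines make $Z$ a Seifert manifold over an annulus with one cone point of order $r$. The closed forms $dy$ and $dt$ have integer periods, and $ds$ is exact. The boundary tori at $s=0$ and $s=1$ are $\partial_\mp Z=\R^2/\Lambda_\mp$, where
\[ \Lambda_-=\{(y,t)\in\Z^2: y\equiv t\bmod r\},\qquad \Lambda_+=\{(y,t)\in\Z^2: y\equiv-t\bmod r\}. \]

\step{Step 2: The fibrations.} All gluing maps below are affine and send $(\frac12,0)$ to $(\frac12,0)$. We give their linear parts, each of which carries $\Lambda_+$ onto $\Lambda_-$.

For $q=1$, put $m_1=m$ and $r=1+2(g-1)/m$. Form $G$ from one block $Z_1$ by gluing $\partial_+Z_1$ to $\partial_-Z_1$ with $(y,t)\mapsto(y+2t,t)$. Put
\[ \omega=n\,ds+m_1\,dt. \]

For $q=2$, put $r=3$ and take coprime positive integers with $m_1+m_2=g-1$. Form $G$ from two blocks. Glue $\partial_+Z_1$ to $\partial_-Z_2$ with $(y,t)\mapsto(-t,y)$, and $\partial_+Z_2$ to $\partial_-Z_1$ with the inverse map $(y,t)\mapsto(t,-y)$. Put
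\[ \omega=\tfrac n2\,ds+m_1\,dt+m_2\,dy\ \text{ on }Z_1,\qquad \omega=\tfrac n2\,ds+m_2\,dt-m_1\,dy\ \text{ on }Z_2. \]

In both cases $\omega$ is a nonsingular closed form on $G$. The arcs $\{y=\frac12,\ t=0\}$ join up to a knot $K$, with $\int_K\omega=n$. The homology of $G$ is generated by $K$ and the homology of the blocks, and the singular fiber of $Z_i$ has period $m_i$. So the coprimality assumptions make the period group equal to $\Z$.

The fiber $S$ of $\omega$ is transverse to the Seifert fibers, and meets a regular fiber of $Z_i$ in $m_ir$ points. The base orbifold has Euler characteristic $-(r-1)/r$. Hence $-\chi(S)=(r-1)\sum m_i=2g-2$, and $S\setminus K\cong S_{g,n}$.

\step{Step 3: The monodromy of $G\setminus K$ is pseudo-Anosov.} For given $q$ and $r$, the pair $(G,K)$ does not depend on $n$ or the $m_i$. So we may check this for the form with $n=m_i=1$, whose fiber has one puncture.

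The Seifert fibers do not match across the gluing tori. Thus $G$ is not Seifert fibered, and the monodromy is not periodic. Suppose that it is reducible. With only one puncture, the reducing curves remain essential in the closed fiber. The boundary of their neighbourhood therefore sweeps out an incompressible torus in $G$ that is disjoint from $K$. This torus is isotopic to one lying over an essential simple closed curve in an annulus with one cone point. Every such curve is boundary parallel, so the torus is isotopic to a gluing torus. But $K$ crosses each gluing torus exactly once, a contradiction.

\step{Step 4: The flow.} Fix a smooth function $\psi\colon[0,1]\times\R/\Z\to[0,1]$ that vanishes near $(\frac12,0)$ and equals $1$ outside the disc of radius $\frac14$ about this point. Given $h>0$, put
\[ V=\psi^2\,\partial_s+\frac{1-\psi^2}{m_ih}\,\partial_t\qquad\text{on }Z_i. \]
This is a smooth vector field on $G$ with $\omega(V)>0$, and $K$ is a closed orbit.

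An orbit entering $Z_i$ at $(y,t)$ crosses the block exactly when $\psi(\cdot,y)$ has no zero. In that case $y$ changes by a locally constant amount, and $t$ increases by $\tau(y)/(m_ih)$, where
\[ \tau(y)=\int_0^1\big(\psi(s,y)^{-2}-1\big)\,ds\ge0. \]
The integral of $\omega$ over this passage is $n/q+\tau(y)/h$.

Let $\delta=\min_s\psi(s,y)$. Since $\psi$ is Lipschitz, $1+\tau(y)\ge c/\delta$. Also $|\tau'(y)|\le C\delta^{-3}$. So $|\tau'|\le C_0e^{\tau}$ for a universal constant $C_0$. Give the boundary tori the metric $dy^2+dt^2$. The gluing maps have norm less than $3$, so the derivative of one passage followed by one gluing has norm at most
\[ 3\Big(1+\frac{|\tau'(y)|}{m_ih}\Big)\le3\Big(1+\frac{C_0}{m_ih}\Big)e^{\tau(y)}. \]
This is at most $\exp(h\int\omega)$ provided that
\begin{equation}\label{condition}
3\Big(1+\frac{C_0}{m_ih}\Big)\le e^{nh/q}\qquad\text{for each }i.
\end{equation}

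Assume \eqref{condition}. The hypothesis of Lemma \ref{entropy} then holds for orbits that cross the gluing tori infinitely often. Any other recurrent orbit stays in one block. There $s$ is nondecreasing, hence constant, so $\psi=0$ on the orbit. Along it $V$ agrees to first order with the periodic field $\partial_t/(m_ih)$, so the linearized flow is bounded. We conclude that $l_{g,n}\le h$.

\step{Final Step:} Put $x=n/(q\min m_i)$, and define $h$ by $nh/q=W(x)+\log(3+3C_0)$. Then $1/(m_ih)\le x/W(x)=e^{W(x)}$, so \eqref{condition} holds. Therefore
\[ n\,l_{g,n}\le qW(x)+C. \]
For $q=1$ this is (1), which also gives (2) when $g=2$. For $g\ge3$ we use $q=2$, and choose $m_1,m_2$ as follows. If $g-1=2$, take $m_1=m_2=1$. Otherwise let them differ by $1$, $2$ or $4$, according as $g-1$ is odd, is $0$ mod $4$, or is $2$ mod $4$. Then they are coprime and at least $(g-1)/6$, and (2) follows.
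\end{proof}

Theorem \ref{upper} is weak when $n$ is much smaller than $g$. The next theorem covers that range. As in \cite{Y2}, which follows \cite{LM,ALM}, a class of Euler characteristic $-2$ is used to reach every genus.

\begin{thm}\label{few}
If $n\ge1$ and $g\ge Cn$, then $l_{g,n}\le C/g$.
\end{thm}

\begin{proof}\ \\
\textbf{Step 1: The manifold.} Let $\Sigma$ be a compact surface of genus two with boundary circles $\partial_1,\partial_2$. Choose homologous nonseparating simple closed curves $\gamma_3,\gamma_4$ that fill $\Sigma$. For example, let $\gamma_4$ be the image of $\gamma_3$ under a high power of a pseudo-Anosov map acting trivially on $H_1(\Sigma)$; such maps are constructed in \cite{Th88}. Let $\beta$ be the pure braid that drags two points once around $\gamma_3$ and $\gamma_4$.

We check that $\beta$ is pseudo-Anosov, by the argument behind Kra's theorem \cite{Kra}. Suppose that $\beta^j$, with $j\ge1$, preserves an essential non-peripheral curve $e$ in the twice-punctured surface. Lifting the dragging isotopy gives a lift of $\beta^j$ to the universal cover of $\Sigma$. It commutes with the deck group and moves the lifts of the two points by conjugates of $\gamma_3^j$ and $\gamma_4^j$. If $e$ bounds a disc in $\Sigma$, the disc contains both points, so $\gamma_3^j$ and $\gamma_4^j$ are conjugate, which is false. Otherwise the lift preserves each lift of $e$ and each of its sides. Then each $\gamma_i^j$ is homotopic into the component of $\Sigma\setminus e$ containing its point. If $e$ is non-peripheral in $\Sigma$, this contradicts filling. If $e$ is peripheral, the annulus it cuts off contains one of the points, making some $\gamma_i$ peripheral. So no such $e$ exists.

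The mapping torus $M$ of $\beta$ is the exterior in $\Sigma\times S^1$ of two homologous knots $K_3,K_4$. Call its boundary tori $T_1,\dots,T_4$, and apply Theorem \ref{cone} to the class $\theta=dt$. We have $x(\theta)=6$.

\step{Step 2: Three more classes.} Pull back from $\Sigma$ integral classes $\kappa$ and $\zeta$ with
\[ \kappa(\gamma_3)=1,\quad\kappa(\partial_1)=0,\qquad\zeta(\gamma_3)=0,\quad\zeta(\partial_1)=1. \]
For $\xi\in\{\kappa,\zeta\}$ and large $j$, the fiber of $j\theta+\xi$ is a $j$-fold cover of $\Sigma$ with $2(j+\xi(\gamma_3))$ discs removed. Hence $x(\kappa)=2$ and $x(\zeta)=0$. Let $\nu$ be the intersection number with a $2$-chain in the interior of $\Sigma\times S^1$ bounded by $K_3-K_4$. It vanishes on $T_1$ and $T_2$, and equals $\pm1$ on the meridians of $K_3$ and $K_4$.

\step{Final Step:} For integers $j\ge1$ and $0\le i<3n$, put
\[ a=n(j\theta+\zeta)+i\kappa+\nu. \]
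This class is primitive, since it equals $\pm1$ on a meridian. As $j\to\infty$, the class $a/(nj)$ tends to $\theta$, uniformly in $n$ and $i$. So there is a universal $j_0\ge4$ such that for $j\ge j_0$ we have $a\in\mathcal C$, $h(a)\le C/(nj)$, and $a(d_T)\ge nj/2$ for each boundary torus $T$.

The fiber has $n$ boundary circles on each of $T_1,T_2$, and one on each of $T_3,T_4$. All of them have at least two prongs. The genus satisfies $2g-2+(2n+2)=x(a)$, that is,
\[ g=3nj+i-n+x(\nu)/2. \]
Every $g\ge Cn$ arises in this way with $j\ge j_0$, and then $g\le Cnj$. Capping off the circles on $T_2$, $T_3$ and $T_4$ gives a pseudo-Anosov map of $S_{g,n}$ with entropy at most $C/g$.
\end{proof}

\section{Lower bounds}

\begin{thm}\label{lower}
Let $f$ be a pseudo-Anosov map of $S_{g,n}$ with entropy $h$, where $g\ge2$. Then either
\begin{equation}\label{two}
nh\ge2\log\frac1{gh}-C,
\end{equation}
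or there is a divisor $m$ of $g-1$, coprime to $n$, such that
\begin{equation}\label{one}
nh\ge\log\frac1{mh}-C.
\end{equation}
\end{thm}

\noindent\textbf{Outline:} Step 1 shows that each orbit of rays of period $O(g)$ forces about $h^{-1}\log(1/gh)$ punctures. Step 2 produces such orbits. Together these steps give \eqref{two}, unless $f$ has a very special isotopy class on the closed surface. In Step 3 we treat that class by estimating the time a puncture needs to cross a long annulus.

We use the notation of Section \ref{flat}, and write $G$ for the mapping torus of $f$ on the \emph{closed} surface $S$. We may assume that $gh\le\epsilon$ for a small universal $\epsilon$, since otherwise \eqref{two} holds for a suitable $C$.

\step{Step 1: Counting punctures along rays.}

\begin{prop}\label{count}
Consider $p$ orbits of rays, containing $k$ rays in total, and put $\ell=\log\frac1{ekh}$.
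\begin{enumerate}
\item We have $(n+6g+10k)h\ge p\ell$.
\item Suppose that $p=1$. Let $O$ be the set of roots, and let $K'\subset G$ be the union of the closed orbits through the marked points outside $O$. Then either $(n+12g+20k)h\ge2\ell$, or some map of a torus into $G$ has algebraic intersection number $\pm1$ with $K'$.
\end{enumerate}
\end{prop}

\begin{proof}
Assume $\ell>0$. Let $J$ be the union of the initial segments of length one of the rays, so that $f(J)\supset J$. Cutting $S$ along $J$ gives a connected surface $\Sigma$ with $\chi(\Sigma)\ge2-2g-k$. The roots and tips of the segments give $2k$ \emph{corners}, which divide $\partial\Sigma$ into $2k$ \emph{sides}.

For a point $y$ on a side, let $|y|\in(0,1)$ be its distance from the root along its ray, and let $k_y$ be the period of the ray. If $|y|<\lambda^{-k_y}$, then $y^+=f^{k_y}(y)$ lies on the same side. We call $[y,y^+]$ a \emph{fundamental interval}.

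For all but finitely many $y$, the vertical leaf leaving $y$ returns to a point $\sigma(y)$ of a side without meeting a singular or marked point. Call this arc the \emph{bridge} $\alpha_y$. Distinct bridges are disjoint, and $\sigma$ is an involution that preserves length. Say that $y$ is \emph{good} if $|y|$ and $|\sigma(y)|$ are both less than $\lambda^{-k_y}$. In that case
\[ \alpha_{y^+}=f^{k_y}(\alpha_y), \]
because the arc on the right has its ends in $J$, and its interior misses $f^{k_y}(J)\supset J$.

\smallskip\noindent\emph{Choosing points.} On each side of period $k'$, take the points $y$ with $|y|>kh$ and $\log|y|\in v+k'h\Z$, where $v$ is uniformly random modulo $k'h$. Let $Y$ be the set of all these points. The set where $|\sigma(y)|\ge\lambda^{-k'}$ has length at most $2k\cdot k'h$. So on the $2k'$ sides of one orbit of period $k'$, the expected number of good points of $Y$ is at least
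\[ \frac1{k'h}\Big(2k'\Big(\log\frac1{kh}-k'h\Big)-\frac{2kk'h}{kh}\Big)=\frac{2\ell}h-2k'. \]
Fix a choice for which all the bridges $\alpha_y$, $y\in Y$, are defined, and $Y$ has at least $2p\ell/h-2k$ good points.

\smallskip\noindent\emph{Discs.} Call a bridge \emph{trivial} if it cuts off from $\Sigma$ a disc containing no corner. Let $y\in Y$ be good, and suppose that $\alpha_y$ cuts off such a disc $D_y$. This disc has geodesic sides and two right angles, so it contains a marked point by Gauss--Bonnet. Its base is an interval with ends $y$ and $\sigma(y)$. The base is disjoint from its image under $f^{k_y}$, since otherwise $\alpha_{y^+}$ would meet $\alpha_y$. So $y$ is the only point of $Y$ in $D_y$. It follows that the discs $D_y$ are pairwise disjoint.

If $y$ is good and $\alpha_y$ is nontrivial, then $\alpha_{y^+}$ is nontrivial. Indeed, suppose that $\alpha_{y^+}$ cuts off a disc $D$ without corners. Then $D'=f^{-k_y}(D)$ meets $f^{-k_y}(J)$ only in its base. The remaining arcs of $J$ start outside $D'$ and do not meet $\partial D'$. So $D'$ shows that $\alpha_y$ is trivial.

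\smallskip\noindent\emph{Quadrilaterals.} Cut $\Sigma$ along all the nontrivial bridges $\alpha_y$ with $y\in Y$. For a resulting region $R$, let $b(R)$ be the number of bridge copies in its boundary and $c(R)$ its number of corners. Put $\iota(R)=b(R)/2+c(R)-\chi(R)$. Then
\[ \sum_R\iota(R)=2k-\chi(\Sigma)\le2g-2+3k. \]
Call $R$ \emph{plain} if it is a disc with $b=2$ and $c=0$. Plain regions have $\iota=0$. Every other region has $\iota\ge\frac12$, and hence $b+c\le2\iota+2\le6\iota$. The number $b+c$ counts the horizontal boundary arcs of the region. So the non-plain regions have at most $12g+18k$ horizontal arcs in all.

Let $y\in Y$ be good with $\alpha_y$ nontrivial. Then $[y,y^+]$ is a union of horizontal arcs of regions, and these intervals do not overlap for different $y$. Discard $y$ if one of the arcs belongs to a non-plain region. The number $N$ of good points that are not discarded, including those with trivial bridges, satisfies
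\begin{equation}\label{N}
N\ge2p\ell/h-12g-20k.
\end{equation}

The plain regions line up along bridges into maximal \emph{bands}. No band closes up, since $\Sigma$ is connected and has corners. So each band is a disc with two horizontal edges. If $y$ is good and not discarded, and $\alpha_y$ is nontrivial, then $\alpha_y$ and $\alpha_{y^+}$ bound a quadrilateral $Q_y$ in a band. Its \emph{near} edge is $[y,y^+]$, and its \emph{far} edge joins $\sigma(y)$ to $f^{k_y}(\sigma(y))$. The quadrilateral contains a marked point. Otherwise, by Gauss--Bonnet, it would be a Euclidean rectangle, whereas $\alpha_{y^+}$ is shorter than $\alpha_y$.

\smallskip\noindent\emph{Proof of (1).} Quadrilaterals whose near edges lie on the same edge of a band do not overlap. So a marked point lies in at most two quadrilaterals. A disc $D_y$ is either disjoint from a given quadrilateral or contained in it. In the second case $y$ is interior to the far edge, because no point of $Y$ is interior to a near edge. Hence a marked point in a disc lies in at most one quadrilateral. Thus $N\le2n$, and (1) follows from \eqref{N}.

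\smallskip\noindent\emph{Proof of (2).} Now all periods equal $k$, so far edges are fundamental intervals too. Suppose first that every quadrilateral contains at least two marked points. We claim that $N\le n$, which gives the first alternative.

Let $Q$ be a quadrilateral containing a disc $D_y$. Then $y$ is the only point of $Y$ on the closed far edge of $Q$. So $Q$ contains no other disc. Nor does it overlap another quadrilateral $Q_{y'}$, for then $y'$ or $(y')^+$ would lie on that far edge, and these points have nontrivial bridges. Assign the marked points of $Q$ half to $Q$ and half to $D_y$. Give each remaining quadrilateral half of each marked point in it, and each remaining disc all its marked points. Every disc and quadrilateral receives at least $1$, and every marked point gives at most $1$. This proves the claim.

Suppose instead that some $Q_y$ contains exactly one marked point. Let $\gamma$ be the path that runs from a root along $J$ to $y$, crosses $\alpha_y$, and follows $J$ back to a root. The paths $\gamma$ and $f^k(\gamma)$ differ by $\partial Q_y$. Sweep $\gamma$ along the suspension flow for time $k$, and close up with $Q_y$. This gives a singular annulus in $G$. Both its boundary circles run for time $k$ along the closed orbit through $O$, and identifying them gives a singular torus. The path $\gamma$ contains no marked point outside $O$. So the torus meets $K'$ exactly once, transversely, in $Q_y$.
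\end{proof}

\step{Step 2: Rays of small period.} Call an orbit of rays \emph{short} if its period is at most $84g$.

\begin{definition}
We call $f$ a \emph{necklace of type $(m,r)$} if, forgetting the marked points, it is isotopic to a map $\phi$ of the following kind. The surface $S$ is a cycle of $m$ annuli alternating with $m$ pieces, each piece having two boundary circles, and $\phi$ rotates this cycle transitively. On each piece $\phi^m$ has order $r\ge2$, with quotient an annulus with one cone point. On each annulus $\phi^{mr}$ is a nonzero power of a Dehn twist.
\end{definition}

\begin{lem}\label{classify}
At least one of the following holds.
\begin{enumerate}
\item There are two distinct short orbits of rays.
\item There is a short orbit of rays, and $b_1(G)=1$.
\item The map $f$ is a necklace of type $(m,r)$ with $m\mid g-1$ and $mr\le84g$. There is a short orbit of rays whose number of roots is divisible by $m$.
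\end{enumerate}
\end{lem}

\begin{proof}
Let $\phi$ be the Nielsen--Thurston form of $f$ on the closed surface. Suppose that it has a pseudo-Anosov piece $P$ of period $j$. The entropy of $f$ is at least that of this piece \cite[Expos\'e 10]{FLP}. Then \eqref{penner} gives $h\ge\log2/(6j|\chi(P)|)\ge\log2/(12g)$, which is false for small $\epsilon$.

So all pieces are periodic. We take $\phi$ isometric on the pieces, for hyperbolic metrics with geodesic boundary, and linear on the annuli between them. We take the reducing system to be minimal, so that every annulus is twisted by a nonzero amount. If $\phi$ is periodic, the only piece is $S$.

For a piece $P$, let $m_P$ be its period, $r_P$ the order of $\phi^{m_P}$ on $P$, and $\mathcal O_P$ the quotient orbifold. Put $k_P=m_Pr_P$. Since $|\chi(\mathcal O_P)|\ge1/42$,
\[ k_P\le42\,m_P|\chi(P)|\le84(g-1). \]

Let $\tilde P$ be a lift of $P$ to the universal cover, and take the lift of $\phi^{k_P}$ that is the identity on $\tilde P$. It shears the adjacent strips, and translates each adjacent piece along a boundary geodesic. So this lift, and each of its nonzero powers, has fixed set exactly $\tilde P$. Thus $P$ is a Nielsen fixed point class of $\phi^{k_P}$, and its index is $\chi(P)$; see \cite[Section 3]{JG}. Let $F_P$ be the corresponding fixed point class of $f^{k_P}$. It has the same index, and $f(F_P)=F_{\phi(P)}$.

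The sets $F_P$ are pairwise disjoint. For if $F_P$ meets $F_{P'}$, then suitable corresponding lifts of $f^{k_P}$ and $f^{k_{P'}}$ have a common fixed point, and hence a common power. The same holds for the lifts of powers of $\phi$, so $\tilde P=\tilde P'$. In particular, the period of a point of $F_P$ is divisible by $m_P$.

By \eqref{index}, more than $|\chi(P)|$ rays rooted in $F_P$ are invariant under $f^{k_P}$. Summing over the orbit of $P$ gives more than $k_P|\chi(\mathcal O_P)|$ rays. They form more than $|\chi(\mathcal O_P)|$ orbits, all short. So if (1) fails, there is only one orbit of pieces, and $\mathcal O=\mathcal O_P$ satisfies $-1<\chi(\mathcal O)<0$. A torus with one cone point has no cyclic manifold cover, because the loop around the cone point is a commutator. Hence $\mathcal O$ is planar with at most two boundary circles. If it has two, it has exactly one cone point.

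Suppose that every reducing curve is reversed by some power of $\phi$. This includes the case of no reducing curves. Let $\xi\in H^1(S;\mathbb Q)$ be invariant. It vanishes on the reducing curves. Its restriction to a piece is pulled back from the planar surface underlying $\mathcal O$, so it vanishes there too. Thus $\xi$ is dual to a combination of reducing curves, and averaging under $\phi$ shows that $\xi=0$. This is case (2).

Otherwise the two sides of some reducing curve give distinct boundary circles of $\mathcal O$. Then $\mathcal O$ is an annulus with one cone point, and there is just one orbit of reducing curves. The two boundary circles of $\mathcal O$ have equally many preimages. So their holonomies generate the same subgroup of $\Z/r_P$. Together they generate the whole group, and hence each does. Thus $P$ has exactly two boundary circles, and $f$ is a necklace of type $(m_P,r_P)$. Finally $\chi(P)$ is even and $2g-2=m_P|\chi(P)|$, so $m_P\mid g-1$.
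\end{proof}

\step{Step 3: Crossing a necklace.} If $f$ is a necklace, its annuli sweep out a nonseparating torus $T\subset G$. Let $u\in H^1(G;\Z)$ be the dual class.

\begin{prop}\label{cross}
Let $f$ be a necklace of type $(m,r)$, with $k=mr\le84g$. Suppose that $u$ is nonzero on the closed orbit through some marked point. Then
\[ nh\ge\log\frac1{mh+(kh)^2}-C. \]
\end{prop}

\begin{proof}
Give $S$ the conformal structure of the flat metric, and the corresponding hyperbolic metric on the closed surface. Let $\mathcal L$ be the set of lifts to $\mathbb H^2$ of the geodesics homotopic to the annuli. Lifts of powers of $f$ act on $\mathcal L$ through the circle at infinity.

For $L\in\mathcal L$, identify $\mathbb H^2$ conformally with a strip $\{0<\Ima z<H\}$, so that $z\mapsto z+1$ generates the stabilizer of $L$ in $\pi_1S$. Then $L$ is the middle line. Put
\[ d_L(z)=\min\{\Ima z,\ H-\Ima z\},\qquad U_L(t)=\{z: d_L(z)>t\}. \]
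The sets $U_L(t)$ are metric neighbourhoods of $L$. The density of the hyperbolic metric lies between $1/d_L$ and $\pi/(2d_L)$, so $\log d_L$ is $1$-Lipschitz.

Let $\rho$ be a lift of $f^m$ preserving $L$. It commutes with $z\mapsto z+1$. Its translation numbers on the two boundary lines are the amounts by which the corresponding lift of $\phi^m$ turns the two boundary circles of the annulus. So they are distinct fractions, each with denominator $r$ in lowest terms. For $|i|\le r$ the map $\rho^i$ is $e^{2kh}$-quasiconformal, and $kh\le84\epsilon$ is small. Put $\delta=1/r+kh\le1$.

\smallskip\noindent\emph{(a) The annulus is long: $H\ge c/(kh)$.} Let $j=\lfloor1/(mh)\rfloor$. Then $\rho^j$ is $e^2$-quasiconformal. Its displacements along the two boundary lines differ by at least $j/r-2$, so the image of each vertical segment has at least this length. Comparing moduli in the quotient cylinder gives $1/H\le e^2H/(j/r-2)^2$. This proves (a). In particular we may assume $H\ge10$ for all $L$.

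\smallskip\noindent\emph{(b) The sets $U_L(t)$, $L\in\mathcal L$, are pairwise disjoint for $t\ge\min\{\frac12,C_1\delta\}$}, where $C_1$ is universal. This is an approximate form of Shimizu's lemma.

For $t=\frac12$ it follows from the collar lemma \cite[Theorem 4.1.1]{Bu}: the standard collar of a geodesic of length $l$ lifts to $U_L(t)$ with $t=l^{-1}\arctan\sinh(l/2)\le\frac12$. Let $t_0\le\frac12$ be the least value for which the sets are disjoint, and suppose that $t_0\ge C_1\delta$. Choose $L\ne L'$ such that $U_L(t_0/2)$ meets $U_{L'}(t_0/2)$. These two sets then overlap on the common perpendicular of $L$ and $L'$. Let $z$ be the point of this perpendicular with $d_{L'}(z)=2t_0$. Disjointness gives $d_L(z)\le t_0$. Also $z$ is either nearer to $L$ than a point of the overlap, or within bounded distance of one. So $d_L(z)\ge ct_0$.

Compose some $\rho^i$, $0\le i<r$, with an integer translation to get a map $\eta$ with translation number $1/r$ on the boundary line containing the ends of $L'$. This map has no fixed point on that line, so $\eta L'\ne L'$. By Lemma \ref{qc}(1) in the strip of $L$, we have $|\eta(z)-z|\le C\delta$. The hyperbolic distance from $z$ to $\eta(z)$ is therefore at most $C\delta/t_0$. For large $C_1$ this gives $\eta(z)\in U_{L'}(t_0)$. But Lemma \ref{qc}(1), applied from the strip of $L'$ to that of $\eta L'$, gives
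\[ d_{\eta L'}(\eta(z))\ge2t_0-Ckh>t_0. \]
This contradicts disjointness, and proves (b).

Now fix $t=\min\{1,C_2\delta\}$ with $C_2$ large. Then the sets $U_L(t/2)$ are disjoint, and the error in Lemma \ref{qc}(1) is less than $t/2$ for all $\rho^i$ with $|i|\le r$.

\smallskip\noindent\emph{(c) If $\Ima z\le t$, then $\Ima\rho^j(z)\le Cte^{2mh|j|}+2$ for all $j$.} Let $R=\{\rho^i(z):0\le i<r\}+\Z$. By Lemma \ref{qc}(1), the points of $R$ have height at most $2t$, and their real parts meet every interval of length $3t$. Let $b$ be the least height of a point of $\rho^j(R)$. Lemma \ref{qc}(2), applied to the maps $\rho^i$, gives $\Ima\rho^j(z)\le2b+2$.

The annulus $\rho^{-j}\{0<\Ima w<b\}/\Z$ has modulus at least $be^{-2mh|j|}$. Each essential loop in it separates $R$ from the lower boundary, so it crosses the vertical segment below every point of $R$. It therefore has length at least $c$ inside $\{\Ima w<3t\}/\Z$, a region of area $3t$. So the modulus is at most $Ct$, which proves (c). The same bound holds for distances from the upper boundary.

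\smallskip\noindent\emph{(d) Counting.} Let $\hat S\to S$ be the infinite cyclic cover that unrolls the cycle of pieces. Let $F$ be the lift of $f^m$ that preserves each lifted annulus up to isotopy. By the hypothesis on $u$, the $F$-orbit of some lifted marked point runs from one end of $\hat S$ to the other.

Fix $L\in\mathcal L$. Its image in $\hat S$ is a separating closed geodesic, with embedded collar $U=U_L(t)/\Z$, and $\rho$ is a lift of $F$. By (a) and Lemma \ref{qc}(2), $F$ maps this geodesic into $U$. So $F$ takes no point from one component of $\hat S\setminus U$ to the other. Hence the orbit has a segment that starts on one side of $U$, ends on the other, and lies in $U$ in between.

We have $\rho^{\pm1}(U_L(t))\subset U_L(t/2)$, and $U_L(t/2)/\Z$ embeds. So the segment lifts to points $z_j=\rho^j(z_0)$, $0\le j\le N$, where $z_0$ and $z_N$ are within $t$ of opposite boundary lines. Say $z_0$ is near the lower one. Let $j$ be the first index with $\Ima z_j\ge H/2$. Applying (c) from both ends gives
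\[ H\le Cte^{2mhj},\qquad H\le Cte^{2mh(N-j+1)}. \]
Multiplying these and using (a), we obtain
\[ (N-1)mh\ge\log\frac Ht-C\ge\log\frac1{kh\delta}-C. \]

The points $z_1,\dots,z_{N-1}$ project to distinct marked points, since the orbit in $\hat S$ is not periodic and $U$ embeds in $S$. The same argument applies to each of the $m$ disjoint collars in $S$. Summing over them gives the proposition, because $kh\delta=mh+(kh)^2$.
\end{proof}

\step{Final Step: Proof of Theorem \ref{lower}.} In case (1) of Lemma \ref{classify}, Proposition \ref{count}(1) with $p=2$ gives \eqref{two}.

In the other cases, apply Proposition \ref{count} to the short orbit provided by the lemma. The first alternative in part (2) gives \eqref{two}. So assume that there is a singular torus $E$ with $E\cdot K'=\pm1$. Let $\omega\in H^1(G;\Z)$ be the fiber class, and let $n'=\omega(K')$ be the number of marked points outside $O$. For small $\epsilon$, part (1) of the proposition gives $n\ge100g$, so $n'\ge2$.

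If $b_1(G)=1$, the class dual to $E$ is an integer multiple of $\omega$. Then $n'$ divides $1$, which is impossible. So we are in case (3) of the lemma. Cutting $G$ along $T$ gives a Seifert manifold $Z$ over an annulus with one cone point. The fibers do not match along $T$, because the twist is nonzero.

The torus $E$ is homologically nontrivial in an aspherical manifold, so it is $\pi_1$-injective. It is therefore homotopic into $Z$. The group $H_2(Z)$ is generated by a boundary torus, so $[E]$ is an integer multiple of $[T]$. Hence $u(K')=\pm1$.

The restriction of $u$ to $S$ is dual to the sum of $m$ homologous curves. So $u$ vanishes modulo $m$ on $\pi_1S$, and $u\equiv i\omega\pmod m$ for some integer $i$. Evaluating on $K'$ gives $in'\equiv\pm1\pmod m$. Now $n-n'$ is $0$ or $|O|$, and $m$ divides $|O|$. Therefore $m$ is coprime to $n$.

Finally, $u(K')\ne0$, so Proposition \ref{cross} applies. It gives \eqref{one} if $mh\ge(mrh)^2$, and \eqref{two} otherwise. \qed

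\section{Uniform bounds}

\begin{mainthm}
There is a universal constant $A$ such that for all $g\ge2$ and $n\ge0$,
\[ \big|(2g-2+n)\,l_{g,n}-\Phi(g,n)\big|\le A,\qquad\text{where}\quad\Phi(g,n)=\min\Big\{W\Big(\frac n{m(g,n)}\Big),\,2W\Big(\frac ng\Big)\Big\}. \]
\end{mainthm}

\begin{proof}
For $n=0$ this is Penner's theorem, so let $n\ge1$. Theorem \ref{upper} gives $n\,l_{g,n}\le\Phi(g,n)+C$. We also have $g\,l_{g,n}\le C$. This is Theorem \ref{few} when $g/n$ is large. When $g/n$ is bounded, it follows from Theorem \ref{upper}(2) and $W(x)\le x$. Adding the two estimates gives the upper bound.

For the lower bound put $t=n\,l_{g,n}$. Theorem \ref{lower} says that $t\ge q\log(x/t)-C$, where $(q,x)$ is either $(2,n/g)$, or $(1,n/m)$ for some $m\le m(g,n)$. If $t\le qW(x)$, then
\[ t\ge q\log\frac{x}{qW(x)}-C=qW(x)-q\log q-C. \]
So in every case $t\ge qW(x)-C\ge\Phi(g,n)-C$.
\end{proof}

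\begin{proof}[Proof of Corollaries \ref{order} and \ref{limit}]
We have $W(n/g)\le\Phi(g,n)\le2W(n/g)$. By \eqref{penner}, $(2g-2+n)\,l_{g,n}\ge(\log2)/6$. So $(2g-2+n)\,l_{g,n}$ is uniformly comparable to $1+W(n/g)$, and hence to $\log(2+n/g)$. This is Corollary \ref{order}.

For fixed $g$ and large $n$, the first term in $\Phi$ is the smaller one, and it differs from $W(n)$ by at most $\log g$. Since $g\,l_{g,n}$ is bounded, Corollary \ref{limit} follows.
\end{proof}

We have not determined the bounded term in Theorem \ref{main}. For $n=0$ this would answer McMullen's question on the limit of $g\,l_{g,0}$ \cite{Mc}, about which our methods say nothing. In fixed genus, the form of $\Phi$ suggests the following.

\begin{question}
Fix $g\ge2$. Does $n\,l_{g,n}-W(n)$ converge as $n\to\infty$ within each residue class modulo $g-1$?
\end{question}

\end{document}
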